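\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Absence of localization for the Kohmoto model]{Phason motion and absence of localization for the Kohmoto model in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\Z^d$ whose potential codes a circle rotation by two arcs, that is, the 1-cut and 2-cut Kohmoto models in arbitrary dimension. We prove that they have no eigenvalues, for every rationally independent frequency vector, every cut value, every coupling constant and every phase outside $2^{d+1}$ explicit orbits. The proof takes place in internal space: an eigenvector and its mirror image generate a solution at the same energy for every phase, and continuity of the integrated density of states forces these solutions to vanish. A quantitative version gives a lower bound on the spreading of wave packets at all large times. The method also applies to long range hopping, to multi-band host crystals and to hopping models on codimension one tilings. Finally, for any finite range operator with any number of cuts, we show that the eigenvalues of all phases together form a set of packing dimension zero.
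\end{abstract}
\maketitle

\section{Introduction}
A quasicrystal has internal degrees of freedom, and moving them rearranges the material through local jumps, the phason flips. Kellendonk and Scaglione \cite{KS} showed how this motion accounts for the gap labels of one-dimensional cut and project models. Here we ask what it implies for the energies in the spectrum. Ever since the first such models were introduced \cite{KKT}, their electronic states have been expected to escape Anderson localization, however strong the potential. The known proofs of this rest on transfer matrices, and little of them survives in dimension two or three. We show that phason motion can replace transfer matrices. It is the internal space, and not the physical space, which has to be one-dimensional.

Our main model is the following. Let $\theta\in\R^d$ be such that $1,\theta_1,\dots,\theta_d$ are rationally independent, let $\kappa\in(0,1)$ and $\lambda\in\R$. For a phase $\phi\in\T=\R/\Z$ define on $\ell^2(\Z^d)$
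\begin{equation}\label{eq-model}
H_\phi\psi(n)=\sum_{|m-n|=1}\psi(m)+\lambda\,\chi_{(0,\kappa]}(\phi+n\cdot\theta)\,\psi(n).
\end{equation}
We write $\Gamma=\{n\cdot\theta: n\in\Z^d\}\subset\T$. In the terminology of \cite{KS}, where $d=1$, this is a 1-cut model if $\kappa\in\Gamma$ and a 2-cut model otherwise. For $d\geq2$ it describes identical impurities placed on a cut and project set, and it does not separate into one-dimensional operators.

For $d=1$ much is known. If $\kappa=\theta$, the spectrum has Lebesgue measure zero for $\lambda\ne0$ \cite{BIST} and no phase has eigenvalues \cite{DKL}. For general $\kappa$, eigenvalues were excluded for generic $\phi$ in \cite{HKS}, and for almost all $\theta$ and $\phi$ in \cite{DP,Kam}. Hetzel and Pavlov \cite{HP} recently obtained absence of eigenvalues for almost all $\phi$ and all but countably many $(\theta,\kappa)$.

For $d\geq 2$, the rigorous theory of the spectral type of quasicrystals has concentrated on separable models, see \cite{DEG}. Beyond these there is the criterion of Gordon and Nemirovski \cite{GN}. It requires extremely good periodic approximation, and Han and Yang \cite{HY} used it to exclude eigenvalues for rough potentials and Baire generic frequencies. Simulations on two- and three-dimensional tilings with algebraic slopes point to states which are not localized \cite{TVMM}. On the other hand, if the step function in \eqref{eq-model} is replaced by a cosine \cite{CD} or a sawtooth \cite{CSZ}, one has localization for Diophantine $\theta$ and large $\lambda$.

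Can \eqref{eq-model} localize when $d\geq2$? Our main result (Theorem~\ref{thm-main} and Corollary~\ref{cor-main}) is that for all $d,\theta,\kappa,\lambda$ as above
\begin{equation}\label{eq-result}
2\phi-\kappa\notin\Gamma\quad\Longrightarrow\quad H_\phi\text{ has purely continuous spectrum.}
\end{equation}
The excluded phases form $2^{d+1}$ orbits. No Diophantine or Liouville condition is imposed, and $\lambda$ need be neither small nor large. To our knowledge, this is the first result of its kind for a non-separable quasicrystal which does not depend on periodic approximation.

The result has a dynamical counterpart (Theorem~\ref{thm-transport}). For every $\sigma>d$ and almost all $(\theta,\phi)$, a particle which starts at the origin is found, on average over any long time $T$ and with probability at least $1/20$, at a distance
\[
|n|>c\,(\log T)^{1/\sigma}.
\]
If one sets aside the energies at which the integrated density of states (IDS) jumps, then \eqref{eq-result} extends to any summable translation invariant hopping, to multi-band host crystals without any symmetry, and to hopping models on codimension one tilings (Section~\ref{sec-other}).

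With more cuts, or with general pattern equivariant hopping, we prove a weaker statement which needs no special form of the operator (Theorem~\ref{thm-dim}):
\begin{equation}\label{eq-dim}
\dim_{P}\ \bigcup_{\phi\in\T}\{\text{eigenvalues of }H_\phi\}=0,
\end{equation}
where $\dim_P$ is the packing dimension. In particular, the spectrum is almost surely continuous wherever the IDS is H\"older continuous.

Let us indicate where the ideas come from. Crossing a cut is a perturbation of rank one, and a reflection exchanges the two cuts. These two facts are used in \cite{KS} to show that the second gap label takes only two values, and they are also behind \eqref{eq-result}. Vidal and Mosseri \cite{VM} observed that a codimension one hopping model becomes a Toeplitz-like matrix when the sites are ordered by their internal coordinate. Kernels and inverses of finite Toeplitz matrices are classically described by Bezoutians, as in the Gohberg--Semencul formula, see \cite{HR}. For convolution equations on an interval with almost periodic symbol see \cite{KaSp}. Our main tool is a Bezoutian for a densely ordered set of sites, which we control by averaging over the phase. Pairing an eigenvector with its mirror image in a determinant, at the price of countably many phases, is an idea from the study of the critical almost Mathieu operator \cite{Del,AJM}. The proof of \eqref{eq-dim} uses a form of low displacement rank \cite{KKM}.

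\section{Covariant families and internal space}

\subsection{All phases in one Hilbert space}
Let $\ell^2(\T)$ be the space of functions on $\T$ which are square summable for the \emph{counting} measure, with standard basis $(e_x)_{x\in\T}$. Its elements have countable support. Scalar products are linear in the second argument. The phason shift is $S_s\psi(x)=\psi(x-s)$.

We allow any hopping amplitudes $(a_n)\in\ell^1(\Z^d)$ with $a_{-n}=\overline{a_n}$ and put
\begin{equation}\label{eq-H}
K=\sum_{n\in\Z^d}a_nS_{n\cdot\theta},\qquad H=K+\lambda\chi_W,\qquad H'=K+\lambda\chi_{W'},
\end{equation}
where $W=(0,\kappa]$ and $W'=[0,\kappa)$. The map $n\mapsto\phi+n\cdot\theta$ identifies $\Z^d$ with the orbit $\phi+\Gamma$, and $H_\phi$ denotes the restriction of $H$ to $\ell^2(\phi+\Gamma)$. For nearest neighbour hopping this is \eqref{eq-model}. So $H$ is the direct sum of the $H_\phi$, with one summand for each orbit.

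The mirror image of $\psi$ is
\[
\tilde\psi(x)=\overline{\psi(\kappa-x)}.
\]
The anti-unitary map $\psi\mapsto\tilde\psi$ commutes with $K$ and intertwines $H$ with $H'$. We also note that
\begin{equation}\label{eq-swap}
S_{-\kappa}HS_\kappa=\lambda+K-\lambda\chi_{(0,1-\kappa]},
\end{equation}
and that $S_{-\kappa}$ intertwines the mirror maps for $\kappa$ and $1-\kappa$. We are therefore free to exchange $W$ with its complement.

\subsection{The trace and the integrated density of states}
A bounded operator $B$ on $\ell^2(\T)$ is \emph{covariant} if it preserves each $\ell^2(\phi+\Gamma)$ and the functions $x\mapsto\langle e_x,Be_{x+n\cdot\theta}\rangle$ are Borel. Covariant operators form a $*$-algebra which is stable under bounded Borel functional calculus, and
\[
\tau(B)=\int_\T\langle e_x,Be_x\rangle\,dx
\]
is a positive trace on it. For $y\in\R$ we write $B^{(y)}=S_yBS_{-y}$. Then $\tau(B^{(y)})=\tau(B)$, and $H^{(y)}=K+\lambda\chi_{W+y}$.

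We call a covariant operator \emph{local} if $\sup_x\sum_{x'}|\langle e_x,Be_{x'}\rangle|<\infty$. Local operators form an algebra which contains all $H^{(y)}$, and they act through their matrices on bounded functions.

The density of states is the measure $N(I)=\tau(\chi_I(H))$, and the IDS is its distribution function. Thus
\begin{equation}\label{eq-noatom}
N(\{E\})=0\quad\Longleftrightarrow\quad\chi_{\{E\}}(H)e_x=0\ \text{ for Lebesgue almost all }x.
\end{equation}
We use the theorem of Craig and Simon \cite{CS} that the IDS of a nearest neighbour Schr\"odinger operator on $\Z^d$ with bounded ergodic potential is log-H\"older continuous. For \eqref{eq-model} it gives a constant $C$ such that
\begin{equation}\label{eq-CS}
N([E-\eta,E+\eta])\leq\frac{C}{\log(1/\eta)}\qquad(E\in\R,\ 0<\eta\leq\tfrac12).
\end{equation}

\section{The Bezoutian}\label{sec-bez}
For $f,g\in\ell^2(\T)$ let $(f*g)(z)=\sum_qf(z-q)g(q)$. This product is commutative, and
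\[
\|f*g\|_\infty\leq\|f\|\,\|g\|,\qquad K(f*g)=(Kf)*g=f*(Kg).
\]
We identify $[0,\kappa]\subset\R$ with its image in $\T$. If $u$ is supported there and $y\in\R$, then $u_{>y}$ denotes the restriction of $u$ to $\{q\in[0,\kappa]:q>y\}$.

Let $\psi,\psi',u,u'\in\ell^2(\T)$ have norm at most $1$, with $u$ supported in $W$ and $u'$ in $W'$. Their \emph{Bezoutian} is the family of bounded functions
\begin{equation}\label{eq-bez}
\Phi_y=\psi*u'_{>y}-\psi'*u_{>y}=\sum_{q\in[0,\kappa],\ q>y}\big(u'(q)S_q\psi-u(q)S_q\psi'\big),\qquad y\in\R .
\end{equation}
The sum converges absolutely at each point, and $\Phi_y=0$ for $y\geq\kappa$.

\subsection{Solutions for the shifted window}
The following lemma is the place where we use that the window is an interval.

\begin{lemma}\label{lem-support}
Let $v,v'\in\ell^2(\T)$ vanish on $W$ and on $W'$, respectively. Put
\[
U_y=u*u'_{>y}-u'*u_{>y},\qquad V_y=v*u'_{>y}-v'*u_{>y},\qquad w=v*u'-v'*u.
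\]
For every $y\in\R$, the function $U_y$ is supported in $W+y$, and $V_y(z)\in\{0,w(z)\}$ for all $z\in W+y$.
\end{lemma}
\begin{proof}
If $y<0$ then $U_y=0$ and $V_y=w$. If $y\geq\kappa$ then $U_y=V_y=0$. Let $0\leq y<\kappa$. By commutativity,
\[
U_y=(u-u_{>y})*u'_{>y}-(u'-u'_{>y})*u_{>y}.
\]
Both terms are supported in $[0,y]+(y,\kappa]=W+y$.

Suppose that $z\in[\kappa,\kappa+y]$. We have
\[
V_y(z)=\sum_{y<q<\kappa}v(z-q)u'(q)-\sum_{y<q\leq\kappa}v'(z-q)u(q).
\]
In the first sum $z-q\in(0,\kappa)$ and in the second $z-q\in[0,\kappa)$. Hence $V_y(z)=0$.

Suppose that $z\in(y,\kappa)$. Then
\[
w(z)-V_y(z)=\sum_{0\leq q\leq y}\big(v(z-q)u'(q)-v'(z-q)u(q)\big).
\]
In each term $z-q\in(0,\kappa)$, so $V_y(z)=w(z)$.
\end{proof}

The function $w$ plays the role of a Wronskian. It vanishes for two eigenvectors with the same energy.

\begin{lemma}\label{lem-equation}
Let $\psi,\psi'$ be unit vectors, $u=\chi_W\psi$ and $u'=\chi_{W'}\psi'$. For $E\in\R$ put $f=(H-E)\psi$ and $f'=(H'-E)\psi'$. Then, for all $y\in\R$,
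\[
\|(H^{(y)}-E)\Phi_y\|_\infty\leq2\,(\|f\|+\|f'\|).
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem-support} with $v=\psi-u$ and $v'=\psi'-u'$. Then $\Phi_y=U_y+V_y$ and $w=\psi*u'-\psi'*u$. We have $\lambda u=f-(K-E)\psi$ and $\lambda u'=f'-(K-E)\psi'$. Since $K$ can be moved from one factor of a convolution to the other, this gives
\[
\lambda w=\psi*f'-\psi'*f,\qquad (K-E)\Phi_y=f*u'_{>y}-f'*u_{>y}-\lambda U_y .
\]
As $\chi_{W+y}U_y=U_y$, we obtain
\[
(H^{(y)}-E)\Phi_y=f*u'_{>y}-f'*u_{>y}+\lambda\chi_{W+y}V_y .
\]
The last term is bounded by $\|\lambda w\|_\infty\leq\|f\|+\|f'\|$, and the first two together have the same bound.
\end{proof}

\subsection{Averaging over the phason motion}
We do not know that $\Phi_y$ is square summable. The next estimate is a substitute.

\begin{lemma}\label{lem-average}
Let $B$ be local, $z\in\T$ and $h>0$. Then any Bezoutian \eqref{eq-bez} satisfies
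\begin{equation}\label{eq-av1}
\int_\R\big|\big(B^{(y)}(\Phi_y-\Phi_{y+h})\big)(z)\big|\,dy\leq\int_0^h\big(\|BS_s\psi\|+\|BS_s\psi'\|\big)\,ds .
\end{equation}
In particular
\begin{equation}\label{eq-av2}
\int_{-1}^1\big|(B^{(y)}\Phi_y)(z)\big|\,dy\leq\int_0^2\big(\|BS_s\psi\|+\|BS_s\psi'\|\big)\,ds\leq4\|B\| .
\end{equation}
\end{lemma}
\begin{proof}
The function $\Phi_y-\Phi_{y+h}$ is the part of the sum \eqref{eq-bez} with $y<q\leq y+h$. Since $B$ is local, it may be applied term by term. With $s=q-y$ we have $(B^{(y)}S_q\psi)(z)=(BS_s\psi)(z+s-q)$. Hence the terms containing $\psi$ contribute at most
\[
\int_0^h\sum_q|u'(q)|\,|(BS_s\psi)(z+s-q)|\,ds\leq\int_0^h\|BS_s\psi\|\,ds,
\]
by the Cauchy--Schwarz inequality in $q$. The terms containing $\psi'$ are treated in the same way. For \eqref{eq-av2} take $h=2$ and note that $\Phi_{y+2}=0$ for $y\geq-1$.
\end{proof}

\begin{prop}\label{prop-rigid}
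Let $H$ be any self-adjoint local operator and suppose that $\chi_{\{E\}}(H)e_x=0$ for almost all $x$. If a Bezoutian with $u\neq0$ satisfies $H^{(y)}\Phi_y=E\Phi_y$ for all $y$, then $\psi'$ is a multiple of $\psi$.
\end{prop}
\begin{proof}
Fix $b>\|H-E\|$ and consider the polynomials
\begin{equation}\label{eq-p}
p_D(x)=\big(1-(x-E)^2/b^2\big)^D,\qquad D=1,2,\dots
\end{equation}
Then $0\leq p_D(H)\leq1$ and $p_D(H)\to\chi_{\{E\}}(H)$ strongly. The supports of $\psi$ and $\psi'$ are countable, so $\chi_{\{E\}}(H)$ annihilates $S_s\psi$ and $S_s\psi'$ for almost all $s$. Since $p_D(H^{(y)})\Phi_y=\Phi_y$, estimate \eqref{eq-av2} and dominated convergence give, for every $z$,
\[
\int_{-1}^1|\Phi_y(z)|\,dy\leq\int_0^2\big(\|p_D(H)S_s\psi\|+\|p_D(H)S_s\psi'\|\big)\,ds\longrightarrow0 .
\]
By \eqref{eq-bez}, $\Phi_y(z)$ is the mass of $(y,\infty)$ for a finite atomic complex measure on $[0,\kappa]$. It is right continuous in $y$, and so it vanishes on all of $(-1,1)$. Hence all atoms vanish:
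\[
u'(q)\psi(z-q)=u(q)\psi'(z-q)\qquad(q\in[0,\kappa],\ z\in\T).
\]
It remains to choose $q$ with $u(q)\neq0$.
\end{proof}

Lemma~\ref{lem-support}, Lemma~\ref{lem-average} and Proposition~\ref{prop-rigid} hold with the same proofs if $\T$ is replaced by $\R$ and $\Gamma$ by a countable subgroup of $\R$. The last two also hold for $\C^r$-valued $\psi,\psi'$ and scalar $u,u'$.

\section{The Kohmoto model}

\subsection{Absence of eigenvalues}

\begin{theorem}\label{thm-main}
Let $H$ be as in \eqref{eq-H} and let $N(\{E\})=0$. Then the kernel of $H-E$ in $\ell^2(\T)$ has dimension at most one, and each of its elements is proportional to its mirror image. In particular, $E$ is an eigenvalue of $H_\phi$ for at most one orbit of phases, and such a phase satisfies $2\phi-\kappa\in\Gamma$.
\end{theorem}
\begin{proof}
Let $\psi$ and $\psi_0$ be unit vectors in the kernel and put $\psi'=\tilde\psi_0$, so that $H'\psi'=E\psi'$. By \eqref{eq-swap} we may assume that $u=\chi_W\psi\neq0$. Lemma~\ref{lem-equation} gives $H^{(y)}\Phi_y=E\Phi_y$ for all $y$. By \eqref{eq-noatom} and Proposition~\ref{prop-rigid}, $\psi$ is proportional to $\tilde\psi_0$. This proves the first statement.

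The restriction of $\psi$ to any orbit lies again in the kernel, so $\psi$ is supported in a single orbit $\phi+\Gamma$. Its mirror image is supported in $\kappa-\phi+\Gamma$, and the two orbits must coincide.
\end{proof}

\begin{coro}\label{cor-main}
Let $d\geq1$, let $1,\theta_1,\dots,\theta_d$ be rationally independent, $\kappa\in(0,1)$ and $\lambda\in\R$. Let $H_\phi$ be the operator \eqref{eq-model}.
\begin{enumerate}
\item If $2\phi-\kappa\notin\Gamma$, then $H_\phi$ has purely continuous spectrum. This covers all but $2^{d+1}$ orbits of phases.
\item If $2\phi+m\cdot\theta=\kappa$ in $\T$, then every eigenvalue of $H_\phi$ is simple, and its eigenvector is even or odd under $n\mapsto m-n$.
\end{enumerate}
\end{coro}
\begin{proof}
By \eqref{eq-CS}, Theorem~\ref{thm-main} applies to every $E$. The number of excluded orbits is the index of $\Gamma$ in $\{x\in\T:2x\in\Gamma\}$, which is $2^{d+1}$. In (2) the eigenvector can be chosen real, and then $\tilde\psi=\pm\psi$.
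\end{proof}

\subsection{Interpretation}
If $\psi$ lives on the orbit of $\phi$ and $\psi'=\tilde\psi$, then $\Phi_y$ lives on the orbit of $\kappa$, whatever $\phi$ is. As $y$ varies, the window slides over this fixed set of sites. The function $\Phi_y$ changes by the jumps displayed in \eqref{eq-bez}, and it remains a solution at the energy $E$. A single eigenvector without mirror symmetry would thus produce a level which does not move at all under the phason motion. Such a level is a jump of the IDS.

\subsection{Approximate eigenvectors}
In the rest of this section $H$ is the nearest neighbour operator \eqref{eq-model}. Constants denoted $C,C_1,C_2$ depend only on $d,\theta,\kappa,\lambda$.

\begin{prop}\label{prop-quasi}
Let $0<\delta\leq\frac12$. Let $F\subset\T$ be a finite set, disjoint from $\kappa-F$, such that distinct points of $F\cup(\kappa-F)$ have distance at least $\delta$. If $\|\psi\|=1$ and $\|\psi-\chi_F\psi\|\leq\frac14$, then
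\[
\|(H-E)\psi\|\geq e^{-C_2/\delta}\qquad\text{for all }E\in\R.
\]
\end{prop}
\begin{proof}
Put $\eps=\|(H-E)\psi\|$. By \eqref{eq-swap} we may assume that $u=\chi_W\psi$ has $\|u\|^2\geq\frac12$. We may also assume $|E|\leq2d+|\lambda|+1$, as otherwise $\eps\geq1$. Form the Bezoutian with $\psi'=\tilde\psi$ and $u'=\tilde u$. We estimate
\[
I=\int_{-\delta}^{\kappa}|\Phi_y(\kappa)-\Phi_{y+\delta}(\kappa)|\,dy=\int_\R\Big|\sum_{y<q\leq y+\delta}\big(|\tilde u(q)|^2-|u(q)|^2\big)\Big|\,dy
\]
from both sides.

\emph{Lower bound.} Split $u$ into its parts on and off $F$, and $\tilde u$ accordingly. An interval $(y,y+\delta]$ contains at most one point of $F\cup(\kappa-F)$, so the parts on $F$ and on $\kappa-F$ do not cancel. Hence
\begin{equation}\label{eq-lower}
I\geq2\delta\big(\|\chi_Fu\|^2-\|u-\chi_Fu\|^2\big)\geq2\delta\big(\tfrac12-\tfrac2{16}\big)=\tfrac34\delta .
\end{equation}

\emph{A cut-off.} Let $D\geq16$ and let $p=p_D$ be as in \eqref{eq-p}, with $b=4d+2|\lambda|+2$. Put
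\[
A=\tfrac12\big(p(H)^2+p(H^{(\delta)})^2\big),\qquad Q=(1-A)^D .
\]
These operators are local and lie between $0$ and $1$. We have $Qp(H)^2Q\leq2A(1-A)^{2D}\leq1/D$, and likewise for $H^{(\delta)}$. Thus
\begin{equation}\label{eq-Qp}
\|Qp(H)\|\leq D^{-1/2},\qquad\|Q^{(-\delta)}p(H)\|=\|Qp(H^{(\delta)})\|\leq D^{-1/2}.
\end{equation}
Let $\omega(x)=x/(1+x)$. For positive covariant $X,Y$,
\[
\tau\big((1+X+Y)^{-1}X\big)=\tau\big(X^{1/2}(1+X+Y)^{-1}X^{1/2}\big)\leq\tau(\omega(X)),
\]
and so $\tau(\omega(X+Y))\leq\tau(\omega(X))+\tau(\omega(Y))$. On $[0,1]$ we have $1-(1-x)^D\leq\min(1,Dx)\leq2\omega(Dx)$. With \eqref{eq-CS} this gives
\begin{equation}\label{eq-trQ}
\begin{split}
\tau(1-Q)&\leq4\int\omega(Dp^2/2)\,dN\\
&\leq4N([E-D^{-1/4},E+D^{-1/4}])+2De^{-2\sqrt D/b^2}\leq\frac C{\log D}.
\end{split}
\end{equation}

\emph{Upper bound.} Write
\[
\Phi_y-\Phi_{y+\delta}=(1-Q)^{(y)}(\Phi_y-\Phi_{y+\delta})+Q^{(y)}\Phi_y-(Q^{(-\delta)})^{(y+\delta)}\Phi_{y+\delta}.
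\]
To the first term we apply \eqref{eq-av1} with $h=\delta$. We have
\[
\|(1-Q)S_s\psi\|\leq\tfrac14+\Big(\sum_{x\in F}\|(1-Q)e_{x+s}\|^2\Big)^{1/2}.
\]
The arcs $x+(0,\delta)$, $x\in F$, are disjoint. So the integral of the sum over $s\in(0,\delta)$ is at most $\tau((1-Q)^2)\leq\tau(1-Q)$. The same holds for $\tilde\psi$ and $\kappa-F$. By the Cauchy--Schwarz inequality, the first term contributes at most $\frac\delta2+2\sqrt{\delta\,\tau(1-Q)}$ to $I$.

Each of the other two terms contributes at most $\int_{-1}^1|(B^{(y)}\Phi_y)(\kappa)|\,dy$, where $B=Q$ or $B=Q^{(-\delta)}$. Write $p(x)=1+(x-E)g(x)$, so that
\[
B=Bp(H)-Bg(H)(H-E).
\]
By the mean value theorem $\|g(H)\|\leq2D/b\leq D$. The operator $Bg(H)$ is a polynomial of degree at most $6D^2$ in nearest neighbour operators. Each of its rows therefore has at most $(13D^2)^d$ non-zero entries, and $\ell^1$-norm at most $13^{d/2}D^{d+1}$. By Lemma~\ref{lem-equation}, $\|(H^{(y)}-E)\Phi_y\|_\infty\leq4\eps$. Together with \eqref{eq-av2} and \eqref{eq-Qp} we get
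\[
\int_{-1}^1|(B^{(y)}\Phi_y)(\kappa)|\,dy\leq4D^{-1/2}+CD^{d+1}\eps .
\]

\emph{Comparison.} Using \eqref{eq-lower} and \eqref{eq-trQ} we arrive at
\[
\frac\delta4\leq2\sqrt{\frac{C\delta}{\log D}}+8D^{-1/2}+2CD^{d+1}\eps .
\]
Take $D=\lceil e^{C_1/\delta}\rceil$, with $C_1$ so large that the first two terms on the right add up to at most $\delta/8$ for all $\delta\le\frac12$. Then $\eps\geq\delta/(16CD^{d+1})\geq e^{-C_2/\delta}$.
\end{proof}

\subsection{Spreading of wave packets}
Let $\delta_n$ be the standard basis of $\ell^2(\Z^d)$. The time averaged probability of finding at $n$ a particle which starts at $0$ is
\[
P_T(n)=\frac2T\int_0^\infty e^{-2t/T}\,|\langle\delta_n,e^{-itH_\phi}\delta_0\rangle|^2\,dt .
\]
We write $\|x\|_\T$ for the distance from $x$ to $\Z$.

\begin{theorem}\label{thm-transport}
Let $H_\phi$ be the operator \eqref{eq-model}. Suppose that there are $\gamma,\sigma>0$ such that
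\[
\|n\cdot\theta\|_\T\geq\frac{\gamma}{(1+|n|)^{\sigma}}\quad(n\neq0),\qquad\|2\phi-\kappa+n\cdot\theta\|_\T\geq\frac{\gamma}{(1+|n|)^{\sigma}}\quad(n\in\Z^d).
\]
Then there is $c>0$ such that, for all sufficiently large $T$,
\[
\sum_{|n|>c(\log T)^{1/\sigma}}P_T(n)\geq\frac1{20}.
\]
For every $\sigma>d$ the hypothesis holds, with some $\gamma$, for almost all $(\theta,\phi)$.
\end{theorem}
\begin{proof}
The last statement follows from the Borel--Cantelli lemma.

Let $R=c(\log T)^{1/\sigma}$. The set $F=\{\phi+n\cdot\theta:|n|\leq R\}$ satisfies the hypothesis of Proposition~\ref{prop-quasi} with $\delta=\gamma(1+2R)^{-\sigma}$. If $c$ is small, then $e^{-C_2/\delta}\geq T^{-1/4}$ for all large $T$.

Let $\psi_E=(H-E-i/T)^{-1}e_\phi$. By Plancherel's theorem,
\[
P_T(n)=\frac1{\pi T}\int_\R|\psi_E(\phi+n\cdot\theta)|^2\,dE .
\]
In particular $(\pi T)^{-1}\|\psi_E\|^2\,dE$ is a probability measure. As $\|\psi_E\|\leq\operatorname{dist}(E,\operatorname{spec}H)^{-1}$, it gives mass $O(T^{-1/2})$ to the energies with $\|\psi_E\|\leq T^{1/4}$.

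For all other energies, $\|(H-E)\psi_E\|\leq1<T^{-1/4}\|\psi_E\|$. Proposition~\ref{prop-quasi} then forces $\|\psi_E-\chi_F\psi_E\|^2>\frac1{16}\|\psi_E\|^2$. Integrating over $E$ gives $\sum_{|n|>R}P_T(n)\geq\frac1{16}-O(T^{-1/2})$.
\end{proof}

\section{Other models with an interval as window}\label{sec-other}

\subsection{Impurities in a multi-band crystal}
Let now the $a_n$ be summable $r\times r$ matrices with $a_{-n}=a_n^*$, and let $\zeta\in\C^r$ be a unit vector, the orbital on which the impurities act. On $\ell^2(\T,\C^r)$ consider
\[
H=K+\lambda\,\chi_W\otimes|\zeta\rangle\langle\zeta| .
\]
The trace $\tau$ now includes the matrix trace. The host $K$ need not have inversion or time reversal symmetry. It may, for instance, be a Chern insulator. There is then no mirror map, but an eigenvector still has a partner.

\begin{prop}\label{prop-host}
Suppose that $E$ is not an eigenvalue of $K$ and that $N(\{E\})=0$. If $2\phi-\kappa\notin\Gamma$, then $E$ is not an eigenvalue of $H_\phi$.
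\end{prop}
\begin{proof}
Let $\psi$ be a unit eigenvector on $\phi+\Gamma$. Put $\rho=\langle\zeta,\psi\rangle_{\C^r}$ and $u=\chi_W\rho$. Then $(K-E)\psi=-\lambda u\zeta$, so $\lambda u\neq0$. The Fourier transform in $n\in\Z^d$ turns this equation into
\[
(\hat a-E)\hat\psi=-\lambda\hat u\,\zeta ,
\]
where $\hat a$ takes Hermitian values. Since $E$ is not an eigenvalue of $K$, we have $\hat\psi=0$ almost everywhere on $\{\hat u=0\}$. Taking the scalar product with $\hat\psi$ shows that $\hat u\,\overline{\hat\rho}$ is real. Let $\mu=\overline{\hat u}/\hat u$ where $\hat u\neq0$, and $\mu=1$ elsewhere. Then $|\mu|=1$, $\mu\hat u=\overline{\hat u}$ and $\mu\hat\rho=\overline{\hat\rho}$.

Define the unit vector $\psi'$ on $\kappa-\phi+\Gamma\cong\Z^d$ by $\hat\psi'=\mu\hat\psi$. Then $\langle\zeta,\psi'\rangle_{\C^r}=\tilde\rho$. With $u'=\tilde u=\chi_{W'}\tilde\rho$ we have
\[
(K-E)\psi'=-\lambda u'\zeta,\qquad\rho*u'-\tilde\rho*u=0 .
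\]
Apply Lemma~\ref{lem-support} with $v=\rho-u$ and $v'=\tilde\rho-u'$, for which $w=0$. It gives $\chi_{W+y}\langle\zeta,\Phi_y\rangle_{\C^r}=U_y$. Since $(K-E)\Phi_y=-\lambda U_y\zeta$, it follows that $H^{(y)}\Phi_y=E\Phi_y$. By Proposition~\ref{prop-rigid}, $\psi$ and $\psi'$ live on the same orbit. Hence $2\phi-\kappa\in\Gamma$.
\end{proof}

\subsection{Codimension one tilings}\label{sec-tilings}
Let $\alpha\in\R^{d+1}$ have positive, rationally independent entries. For $\kappa>0$ and $\phi\in\R$ put
\[
\Lambda_\phi=\{n\in\Z^{d+1}:0<\phi+n\cdot\alpha\leq\kappa\}.
\]
Its projection to $\alpha^\perp$ is a cut and project set. For $\kappa=\sum_j\alpha_j$ it is the vertex set of the canonical tiling of $\alpha^\perp$ by parallelotopes. The generalized Rauzy tilings of \cite{VM,TVMM} are examples.

Let $A_\phi$ be the compression to $\ell^2(\Lambda_\phi)$ of a self-adjoint convolution operator on $\Z^{d+1}$ with summable coefficients $a_n$. For nearest neighbour hopping and the canonical window, this is the adjacency operator of the tiling. The density of states is $N(I)=\frac1\kappa\int_0^\kappa\langle\delta_0,\chi_I(A_\phi)\delta_0\rangle\,d\phi$.

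\begin{prop}\label{prop-tiling}
If $2\phi-\kappa\notin\Z^{d+1}\cdot\alpha$, then every eigenvalue of $A_\phi$ is a jump of the IDS.
\end{prop}
\begin{proof}
After rescaling we may assume $\kappa<1$. We work in $\ell^2(\R)$ with $K=\sum_na_nS_{n\cdot\alpha}$. Let $N(\{E\})=0$ and put
\[
H=\chi_WK\chi_W+(E+1)(1-\chi_W).
\]
Then $\chi_{\{E\}}(H)e_x=0$ for almost all $x\in\R$.

Suppose that $\psi$ is a unit eigenvector of $A_\phi$ for $E$, viewed as a function supported in $W$. Take $u=\psi$ and $u'=\psi'=\tilde\psi$. The functions $v=(E-K)\psi$ and $v'=(E-K)\psi'$ vanish on $W$ and $W'$, respectively, and $w=v*\psi'-v'*\psi=0$. By Lemma~\ref{lem-support}, $\Phi_y=U_y$ is supported in $W+y$, and $(E-K)\Phi_y=V_y$ vanishes there. So $H^{(y)}\Phi_y=E\Phi_y$. By Proposition~\ref{prop-rigid}, $\tilde\psi$ is proportional to $\psi$, which implies $2\phi-\kappa\in\Z^{d+1}\cdot\alpha$.
\end{proof}

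For the canonical window, $\Lambda_\phi$ contains exactly one point of each class of $\Z^{d+1}/\Z(1,\dots,1)\cong\Z^d$. If the hopping has finite range, $A_\phi$ is thus an ergodic family of finite range on $\Z^d$. For such families Lenz and Veseli\'c \cite[Theorem~2.2]{LV} show that the eigenspace of any fixed energy is almost surely spanned by finitely supported eigenvectors. The IDS has only countably many jumps. Hence, for every $\alpha$ as above and almost all $\phi$, the spectrum of $A_\phi$ is purely continuous on the orthogonal complement of the finitely supported eigenvectors.

\section{Models with any number of cuts}
We now consider an arbitrary self-adjoint operator on $\ell^2(\T,\C^r)$ of the form
\begin{equation}\label{eq-general}
H\psi(x)=\sum_{|n|\leq R}a_n(x)\,\psi(x-n\cdot\theta).
\end{equation}
Here the $a_n:\T\to M_r(\C)$ are left continuous step functions whose discontinuities lie in a set $\mathcal C$ of $\ell$ points. This class contains all operators of finite range which are pattern equivariant, with finite radius, for a coding of the rotation by finitely many arcs. By the identification made at the end of Section~\ref{sec-tilings}, it also contains the graph Laplacians of the canonical tilings. As before, $H_\phi$ is the restriction to the orbit of $\phi$.

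\subsection{Overlaps of eigenvectors}
Let $G\subset\R$ be a finitely generated subgroup which contains $1,\theta_1,\dots,\theta_d$, lifts of the points of $\mathcal C$, and lifts of the finitely many phases under consideration. Its dual $\hat G$ is a torus, which we equip with its Haar probability measure. For a function $f$ on $G$, we write $\hat f$ for the function in $L^1(\hat G)$ with Fourier series $\sum_sf(s)\xi(s)$, if there is one. For vectors $\psi,\varphi$ supported in $G/\Z$ put
\[
o_{\psi,\varphi}(s)=e^{-|s|}\langle S_s\varphi,\psi\rangle,\qquad o^+_{\psi,\varphi}=\chi_{(0,\infty)}\,o_{\psi,\varphi}\qquad(s\in G).
\]

\begin{lemma}\label{lem-rank}
Let $\psi_1,\dots,\psi_k$ be eigenvectors of $H$, supported in $G/\Z$, with distinct eigenvalues $E_1,\dots,E_k$. Then $\hat o^+_{\psi_i,\psi_j}$ exists for $i\neq j$. For almost all $\xi\in\hat G$, the matrix with entries $(E_i-E_j)\,\hat o^+_{\psi_i,\psi_j}(\xi)$ and zero diagonal has rank at most $\ell r$.
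\end{lemma}
\begin{proof}
Let $s>0$. Since $S_s\psi_j$ is an eigenvector of $H^{(s)}$,
\[
(E_i-E_j)\langle S_s\psi_j,\psi_i\rangle=\langle S_s\psi_j,(H-H^{(s)})\psi_i\rangle .
\]
The difference $a_n(x)-a_n(x-s)$ is the sum of the jumps $J_{n,c}=a_n(c+)-a_n(c)$ over all $c\in\mathcal C$ and real $t\in(0,s]$ with $x=c+t$ in $\T$. The right hand side is therefore
\[
\sum_{c\in\mathcal C}\ \sum_{0<t\leq s}\Big\langle\psi_j(c-(s-t)),\ \sum_nJ_{n,c}\,\psi_i(c+t-n\cdot\theta)\Big\rangle_{\C^r}.
\]
Let $\beta_{i,\nu}$ and $\beta'_{j,\nu}$, $1\leq\nu\leq\ell r$, be the components of
\[
\Big(\chi_{(0,\infty)}(t)\,e^{-t}\sum_nJ_{n,c}\,\psi_i(c+t-n\cdot\theta)\Big)_{c\in\mathcal C}\quad\text{and}\quad\Big(\chi_{[0,\infty)}(t)\,e^{-t}\,\overline{\psi_j(c-t)}\Big)_{c\in\mathcal C}.
\]
As functions of $t$ they lie in $\ell^2(G)$. We have shown that, for all $i,j$,
\[
(E_i-E_j)\,o^+_{\psi_i,\psi_j}=\sum_{\nu=1}^{\ell r}\beta_{i,\nu}*\beta'_{j,\nu},
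\]
with convolution on $G$. So the matrix in question has the entries $\sum_\nu\hat\beta_{i,\nu}\,\hat\beta'_{j,\nu}\in L^1(\hat G)$.
\end{proof}

To control the dependence of $\hat o^+$ on the vectors we use Kolmogorov's weak type inequality \cite[Chapter~III]{Katz}. It states that, for a trigonometric polynomial $f$ on the circle, its part $f_+$ of positive frequencies satisfies
\begin{equation}\label{eq-weak}
|\{|f_+|>\eta\}|\leq C_0\|f\|_1/\eta\qquad(\eta>0),
\end{equation}
where $C_0$ is an absolute constant.

By a standard transference (compare \cite[Section~8.7]{Rudin}), \eqref{eq-weak} holds on $\hat G$ whenever $f$ and $f_+$ are both integrable. Indeed, Fej\'er means reduce this to trigonometric polynomials. For these, rational approximation of a basis of $G$ gives a homomorphism $\pi:G\to\Z$ which preserves the signs of the finitely many frequencies. One applies \eqref{eq-weak} to $z\mapsto f(\xi z^{\pi})$, $|z|=1$, and integrates over $\xi$.

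\begin{lemma}\label{lem-stable}
Let $\psi,\varphi,\psi_0,\varphi_0$ be unit vectors supported in $G/\Z$, with $\|\psi-\psi_0\|\leq\eps$ and $\|\varphi-\varphi_0\|\leq\eps$. If $\hat o^+_{\psi,\varphi}$ and $\hat o^+_{\psi_0,\varphi_0}$ exist, then they differ by more than $\eta$ on a set of measure at most $2C_0\eps/\eta$.
\end{lemma}
\begin{proof}
By sesquilinearity and \eqref{eq-weak}, it suffices to show that $\hat o_{\psi,\varphi}$ exists for all $\psi,\varphi$ and that $\|\hat o_{\psi,\varphi}\|_1\leq\|\psi\|\,\|\varphi\|$.

Let $\rho(x)=\sqrt2\,e^{-x}\chi_{(0,\infty)}(x)$, so that $\int_\R\rho(x)\rho(x-s)\,dx=e^{-|s|}$. Lift $\psi$ periodically to $G$ and put $\psi^t(x)=\rho(x-t)\psi(x)$, and likewise for $\varphi$. Unfolding the sum over $G$ gives
\[
\int_0^1\|\psi^t\|^2_{\ell^2(G)}\,dt=\|\psi\|^2,\qquad\int_0^1\langle S_s\varphi^t,\psi^t\rangle_{\ell^2(G)}\,dt=o_{\psi,\varphi}(s).
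\]
Hence $\hat o_{\psi,\varphi}(\xi)=\int_0^1\langle\hat\varphi^t(\xi),\hat\psi^t(\xi)\rangle_{\C^r}\,dt$. The bound follows from the Cauchy--Schwarz inequality and Plancherel's theorem.
\end{proof}

\subsection{The size of the set of eigenvalues}

\begin{theorem}\label{thm-dim}
For any operator \eqref{eq-general}, the set $\mathcal E$ of all eigenvalues of all $H_\phi$, $\phi\in\T$, has packing dimension zero, and hence Hausdorff dimension zero.
\end{theorem}
\begin{proof}
Let $k=\ell r+4$ and $M>2$. Below we choose $\eps\in(0,\frac12)$ depending only on $k$ and $M$.

Let $g$ be a finitely supported unit vector in $\ell^2(\Gamma,\C^r)$. Let $J\subset\R$ be an open interval whose length is less than $1$ and less than the distance between any two points of the support of $g$. Denote by $\mathcal E(g,J)$ the set of energies $E$ for which there are $\phi\in J$ and a unit vector $\psi$ on $\phi+\Gamma$ with
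\[
H\psi=E\psi,\qquad\|\psi-S_\phi g\|\leq\eps .
\]
Since $\ell^2(\Gamma,\C^r)$ is separable, countably many of these sets cover $\mathcal E$.

We claim that there are no $L>0$ and $E_1,\dots,E_k\in\mathcal E(g,J)$ with
\begin{equation}\label{eq-sep}
L/M\leq|E_i-E_j|\leq L\qquad(i\neq j).
\end{equation}
Suppose otherwise, and let $\phi_i,\psi_i$ be the corresponding phases and eigenvectors. The $\psi_i$ are orthogonal and $\eps<\frac12$, so the phases are distinct. Order them so that $\phi_1<\dots<\phi_k$, and put $g_i=S_{\phi_i}g$.

We have $\langle S_sg_j,g_i\rangle=\langle S_tg,g\rangle$ with $t=s+\phi_j-\phi_i$. This equals $1$ for $t=0$ and vanishes for $0<|t|\leq|J|$. Therefore
\[
\hat o^+_{g_i,g_j}(\xi)=\frac{m_i}{m_j}\big(c(\xi)+\mathbf 1_{i>j}\big),\qquad m_i=e^{-\phi_i}\xi(\phi_i),\quad c(\xi)=\sum_{t>0}e^{-t}\langle S_tg,g\rangle\,\xi(t),
\]
where the series converges absolutely.

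Apply Lemma~\ref{lem-stable} with $\eta=4C_0k^2\eps$ to each pair $i\neq j$. The exceptional sets have total measure at most $\frac12$. So we can pick $\xi$ outside all of them at which the rank bound of Lemma~\ref{lem-rank} holds. After conjugating with $\operatorname{diag}(m_i)$, we obtain a matrix of rank at most $\ell r$ with entries
\[
(E_i-E_j)\big(c(\xi)+\mathbf 1_{i>j}+\eta_{ij}\big),\qquad|\eta_{ij}|\leq3\eta .
\]
The matrix $c(\xi)(E_i-E_j)$ has rank at most $2$. Hence the matrix
\[
X_{ij}=L^{-1}(E_i-E_j)(\mathbf 1_{i>j}+\eta_{ij})
\]
has rank at most $\ell r+2=k-2$.

Consider the minor of $X$ with rows $2,\dots,k$ and columns $1,\dots,k-1$. If all $\eta_{ij}$ vanish, it is triangular, its entries are bounded by $1$, and by \eqref{eq-sep} its determinant has modulus at least $M^{1-k}$. The $\eta_{ij}$ change each entry by at most $3\eta$. So the determinant is non-zero if $\eps$ is small enough in terms of $k$ and $M$. This contradiction proves the claim.

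By the claim, the intersection of $\mathcal E(g,J)$ with any interval of length $L$ can be covered by $k-1$ intervals of length $2L/M$. Iterating, we find that the bounded set $\mathcal E(g,J)$ has upper box dimension at most $\log(k-1)/\log(M/2)$. This number therefore bounds the packing dimension of $\mathcal E$. Let $M\to\infty$.
\end{proof}

\begin{coro}
Let $H$ be as in \eqref{eq-general}. If the IDS is H\"older continuous on an open interval $I$, then for almost all $\phi$ the spectrum of $H_\phi$ in $I$ is purely continuous. If $H_\phi$ has pure point spectrum for almost all $\phi$, then the density of states is carried by a set of Hausdorff dimension zero.
\end{coro}
\begin{proof}
Let $Z\supset\mathcal E$ be a Borel set of Hausdorff dimension zero. In the first case $N(Z\cap I)=0$, so $\chi_{Z\cap I}(H_\phi)=0$ for almost all $\phi$. In the second case $\chi_{\R\setminus Z}(H_\phi)=0$ for almost all $\phi$, so $N(\R\setminus Z)=0$.
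\end{proof}

\section{Conclusion}
The phason motion, which explains the gap labels of the Kohmoto model, also rules out its localization. It does so in every dimension and at every coupling, because the argument uses only the order of the internal space. With more cuts, the finite rank of the phason flips still confines all eigenvalues to a set of dimension zero.

We have not decided whether the continuous spectrum is singular or absolutely continuous when $d\geq2$, nor whether the $2^{d+1}$ symmetric orbits then carry eigenvalues. We do not claim that the logarithmic bound of Theorem~\ref{thm-transport} is sharp. Lemma~\ref{lem-support} has no evident analogue for the two-dimensional windows of the Penrose and Ammann--Beenker tilings, and our results do not cover these.

\begin{thebibliography}{99}
\bibitem{AJM} A.~Avila, S.~Jitomirskaya and C.~A.~Marx, \emph{Spectral theory of extended Harper's model and a question by Erd\H{o}s and Szekeres}, Invent. Math. \textbf{210} (2017), 283--339.
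\bibitem{BIST} J.~Bellissard, B.~Iochum, E.~Scoppola and D.~Testard, \emph{Spectral properties of one dimensional quasi-crystals}, Comm. Math. Phys. \textbf{125} (1989), 527--543.
\bibitem{CSZ} H.~Cao, Y.~Shi and Z.~Zhang, \emph{Localization for Lipschitz monotone quasi-periodic Schr\"odinger operators on $\Z^d$ via Rellich functions analysis}, Comm. Math. Phys. (2025).
\bibitem{CD} V.~A.~Chulaevsky and E.~I.~Dinaburg, \emph{Methods of KAM-theory for long-range quasi-periodic operators on $\Z^\nu$. Pure point spectrum}, Comm. Math. Phys. \textbf{153} (1993), 559--577.
\bibitem{CS} W.~Craig and B.~Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{90} (1983), 207--218.
\bibitem{DEG} D.~Damanik, M.~Embree and A.~Gorodetski, \emph{Spectral properties of Schr\"odinger operators arising in the study of quasicrystals}, in: Mathematics of Aperiodic Order, Birkh\"auser, 2015; arXiv:1210.5753.
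\bibitem{DKL} D.~Damanik, R.~Killip and D.~Lenz, \emph{Uniform spectral properties of one-dimensional quasicrystals, III. $\alpha$-continuity}, Comm. Math. Phys. \textbf{212} (2000), 191--204.
\bibitem{Del} F.~Delyon, \emph{Absence of localisation in the almost Mathieu equation}, J. Phys. A \textbf{20} (1987), L21--L23.
\bibitem{DP} F.~Delyon and D.~Petritis, \emph{Absence of localization in a class of Schr\"odinger operators with quasiperiodic potential}, Comm. Math. Phys. \textbf{103} (1986), 441--444.
\bibitem{GN} A.~Y.~Gordon and A.~Nemirovski, \emph{Absence of eigenvalues for quasi-periodic lattice operators with Liouville frequencies}, Int. Math. Res. Not. (2017).
\bibitem{HY} R.~Han and F.~Yang, \emph{Generic continuous spectrum for multi-dimensional quasiperiodic Schr\"odinger operators with rough potentials}, arXiv:1712.01782.
\bibitem{HR} G.~Heinig and K.~Rost, \emph{Algebraic Methods for Toeplitz-like Matrices and Operators}, Birkh\"auser, 1984.
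\bibitem{HP} L.~Hetzel and R.~Pavlov, \emph{Periodic structure and Schr\"odinger operators for codings of circle rotations}, arXiv:2609.00301.
\bibitem{HKS} A.~Hof, O.~Knill and B.~Simon, \emph{Singular continuous spectrum for palindromic Schr\"odinger operators}, Comm. Math. Phys. \textbf{174} (1995), 149--159.
\bibitem{KKM} T.~Kailath, S.-Y.~Kung and M.~Morf, \emph{Displacement ranks of matrices and linear equations}, J. Math. Anal. Appl. \textbf{68} (1979), 395--407.
\bibitem{Kam} M.~Kaminaga, \emph{Absence of point spectrum for a class of discrete Schr\"odinger operators with quasiperiodic potential}, Forum Math. \textbf{8} (1996), 63--69.
\bibitem{KaSp} Yu.~I.~Karlovich and I.~M.~Spitkovsky, \emph{Factorization of almost periodic matrix-valued functions and the Noether theory for certain classes of equations of convolution type}, Math. USSR-Izv. \textbf{34} (1990), 281--316.
\bibitem{Katz} Y.~Katznelson, \emph{An Introduction to Harmonic Analysis}, 3rd ed., Cambridge University Press, 2004.
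\bibitem{KS} J.~Kellendonk and L.~Scaglione, \emph{Augmentation and bulk edge correspondence for one dimensional aperiodic tight binding operators}, arXiv:2512.01555.
\bibitem{KKT} M.~Kohmoto, L.~P.~Kadanoff and C.~Tang, \emph{Localization problem in one dimension: mapping and escape}, Phys. Rev. Lett. \textbf{50} (1983), 1870--1872.
\bibitem{LV} D.~Lenz and I.~Veseli\'c, \emph{Hamiltonians on discrete structures: jumps of the integrated density of states and uniform convergence}, Math. Z. \textbf{263} (2009), 813--835; arXiv:0709.2836.
\bibitem{Rudin} W.~Rudin, \emph{Fourier Analysis on Groups}, Interscience, 1962.
\bibitem{TVMM} F.~Triozon, J.~Vidal, R.~Mosseri and D.~Mayou, \emph{Quantum dynamics in two- and three-dimensional quasiperiodic tilings}, Phys. Rev. B \textbf{65} (2002), 220202.
\bibitem{VM} J.~Vidal and R.~Mosseri, \emph{Generalized quasiperiodic Rauzy tilings}, J. Phys. A \textbf{34} (2001), 3927--3938.
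\end{thebibliography}

\end{document}
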